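# Smooth hyperbolicity cones are spectrahedral, and every hyperbolic polynomial divides a definite determinant

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized Lax conjecture was recently proved for strictly hyperbolic polynomials and disproved in general. We prove it for every hyperbolicity cone with smooth boundary, allowing arbitrary singularities elsewhere on the hypersurface. We also prove that the algebraic half of the conjecture holds without any hypothesis: every hyperbolic polynomial divides the determinant of a definite symmetric pencil. The extra factor can be made to cut arbitrarily little from the cone. Finally, we characterize the eigenvalues of symmetric matrices over $\mathbb R[x_1,\dots,x_n]$. The main new tool is a division lemma for imaginary parts on a resolution of singularities.

## 1. Introduction

Let $V$ be a finite-dimensional real vector space. A real form $h$ of degree $d\ge1$ on $V$ is *hyperbolic* with respect to $e$ if $h(e)\neq0$ and $t\mapsto h(x+te)$ has only real roots for every $x\in V$. It is *strictly hyperbolic* if these roots are simple whenever $x\notin\mathbb Re$. Its *hyperbolicity cone* is
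$$\Lambda=\{x\in V: h(x+te)\ne0\text{ for all }t>0\}.$$
The cone has *smooth boundary* if $\nabla h\neq0$ on $\partial\Lambda\setminus\{0\}$.

A *pencil* is a linear map $L$ from $V$ to real symmetric matrices. A cone of the form $\{L\succeq0\}$ is *spectrahedral*. The generalized Lax conjecture asserts that $\Lambda$ is spectrahedral. In its equivalent algebraic form, it asks for a pencil with $L(e)\succ0$ such that

1. $h$ divides $\det L$;
2. $L\succeq0$ on all of $\Lambda$.

### Previous results

- Helton and Vinnikov [HV] proved the conjecture in three variables. In more variables, Brändén [Br] showed that one cannot always take $\det L$ to be a power of $h$.
- Kummer [K1] proved (1) for strictly hyperbolic $h$.
- Netzer and Sanyal [NS] proved that cones with smooth boundary are *projections* of spectrahedral cones. Scheiderer [Sc] extended this to Nash-smooth boundaries, using only $2\times2$ blocks.
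- In September 2026, Kummer and Netzer [KN] reported an AI-found proof of the conjecture for strictly hyperbolic $h$. This hypothesis excludes real singularities anywhere on the projective hypersurface.
- OpenAI then constructed a hyperbolicity cone that is not spectrahedral; see the account in [SS].

The conjecture is also known for several special families, surveyed in [KN]. To my knowledge, both the smooth-boundary case and statement (1) for general $h$ have remained open.

### New results

**Theorem A.** *Every hyperbolicity cone with smooth boundary is spectrahedral.*

**Theorem B.** *Let $h(\tau,\xi)$ be any form on $\mathbb R\times\mathbb R^n$ that is hyperbolic with respect to $(1,0)$. Let $\lambda(\xi)$ be its largest root in $\tau$. For every $\varepsilon>0$ there is a pencil $A(\xi)$ such that $h$ divides $\det(\tau I-A(\xi))$ and*
$$\lambda(\xi)\le\lambda_{\max}(A(\xi))\le\lambda(\xi)+\varepsilon|\xi|\qquad(\xi\in\mathbb R^n).$$

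Thus (1) always holds, and (2) always holds up to an arbitrarily small loss. By OpenAI's counterexample, $\varepsilon=0$ is impossible in general.

Both theorems follow from one statement. Call $x\in\partial\Lambda\setminus\{0\}$ *regular* if $\nabla h(x)\ne0$ and $h$ does not vanish identically on any two-dimensional subspace of $V$ containing $x$.

**Theorem C.** *Let $h$ be hyperbolic. Let $D$ be a compact set consisting of interior points and regular boundary points of $\Lambda$. Then there is a pencil $L$ with*
$$L(e)\succ0,\qquad h\mid\det L,\qquad D\subset\{L\succeq0\}\subset\Lambda .$$

The method also applies to inhomogeneous polynomials.

**Theorem D.** *Let $P=t^m+\sum_{j=1}^m a_j(x)t^{m-j}\in\mathbb R[x_1,\dots,x_n][t]$ have only real roots for every $x\in\mathbb R^n$. Let $k\geq1$ be an integer with $\deg a_j\le jk$ for all $j$. Then $P$ divides the characteristic polynomial of a symmetric matrix over $\mathbb R[x_1,\dots,x_n]$ whose entries have degree at most $k$.*

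So the eigenvalues of symmetric matrices over this ring are exactly the totally real integral elements. The divisibility was known over Dedekind domains [BEG], hence for $n=1$, and for polynomials whose roots are everywhere simple [K2].

**Example.** On $\mathbb R\times\mathbb R^3$, let $h=\tau^4-|\xi|^2\tau^2+(\xi_1^4+\xi_2^4)/8$. Its roots satisfy $2\tau^2=|\xi|^2\pm\sqrt\Delta$, where $\Delta=|\xi|^4-(\xi_1^4+\xi_2^4)/2$. They are real, and the largest is simple for $\xi\neq0$, so Theorem A applies. There is a double root at $\xi=(0,0,1)$. Also $h$ is irreducible, because neither $\Delta$ nor $\xi_1^4+\xi_2^4$ is a square. Any hyperbolic polynomial with the same cone is therefore a multiple of $h$ and is not strictly hyperbolic.

### The idea and its sources

A motivating example is the heat-GLM system of Dhaouadi, Río-Martín and Dumbser [DRD]. They enlarge acoustics by auxiliary fields, coupled through curl terms that vanish on the constrained solutions. The enlarged system is symmetric hyperbolic and has an energy–flux law. The determinant of its symbol is
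$$(\tau^2-c_0^2|\xi|^2)\,(\tau^2-c_h^2|\xi|^2)^3 .$$
For $0<c_h\le c_0$, this solves (1) and (2) for the acoustic polynomial. We construct such an enlargement for an arbitrary hyperbolic polynomial.

If $L(y)v=0$ at a complex frequency $y$, then the energy–flux covector $x\mapsto v^*L(x)v$ is real and annihilates $y$. We build these covectors first and recover $L$ from them. Positivity of $L$ comes from adding a large curl term that vanishes on the constrained modes.

The passage from such covectors to a pencil, including this correction term, is due to [KN], who work on the hypersurface itself. Their construction of the covectors requires all real points to be smooth. We remove that requirement by working on a resolution of singularities. Lemma 2 produces covectors locally above every real singularity, and a flatness argument makes them algebraic.

## 2. Tools

We use four published results.

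**(G) Gårding [Ga].** The cone $\Lambda$ is closed and convex, with interior $\Lambda^\circ=\{x\in\Lambda:h(x)\ne0\}$. The form $h$ is hyperbolic with respect to every point of $\Lambda^\circ$.

**(H) Hironaka [Hi, Main Theorem I\*].** Let $X$ be a reduced irreducible hypersurface in a smooth variety $W$, both defined over $\mathbb R$. There are blow-ups $W_s\to\dots\to W_0=W$, with strict transforms $X_i\subset W_i$, such that $X_s$ is smooth. Each centre $Z_i\subset\operatorname{Sing}X_i$ is smooth and defined over $\mathbb R$, and the multiplicity of $X_i$ is locally constant along $Z_i$.

We write $Y=X_s(\mathbb C)$ and $\pi:Y\to X(\mathbb C)$. The map $\pi$ is surjective, and it is an isomorphism over the smooth locus.

**(S) Serre [Se].** The analytic local ring $\mathcal O^{an}$ of a complex variety is flat over the algebraic local ring $\mathcal O$. Hence every solution over $\mathcal O^{an}$ of a homogeneous linear system with coefficients in $\mathcal O$ is an $\mathcal O^{an}$-linear combination of solutions over $\mathcal O$.

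**(Q) Quillen [Qu]; Catlin and D'Angelo [CD].** Let $M(w,\bar w)$ be a Hermitian matrix of forms of bidegree $(m,m)$ that is positive definite for all complex $w\ne0$. For all large $N$, the form $|w|^{2N}\zeta^*M\zeta$ has a positive definite coefficient matrix with respect to the monomials $w^\alpha\zeta_i$, $|\alpha|=m+N$.

## 3. The division lemma

A *hyperbolic Weierstrass polynomial* is a polynomial
$$P(t,u)=t^m+a_1(u)t^{m-1}+\dots+a_m(u),\qquad u=(u_1,\dots,u_l),$$
where the $a_j$ are real convergent power series vanishing at $0$, and all roots are real for small real $u$. The following fact is classical.

**Lemma 1.** *Such a polynomial has multiplicity $m$ at the origin.*

*Proof.* The sum of the squares of the roots is $a_1^2-2a_2$. This function is analytic, nonnegative for real $u$, and zero at $0$. It is therefore $O(|u|^2)$. So the roots are $O(|u|)$, and $a_j$ vanishes to order at least $j$. ∎

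By *real coordinates* we mean local holomorphic coordinates that commute with complex conjugation. We pull functions back to $Y$ without changing their names.

**Lemma 2 (division).** *In the situation of (H), let $b\in Y$ have real image $\pi(b)$. Suppose that $X$ is defined by a hyperbolic Weierstrass polynomial in real coordinates $(t,u)$ centred at $\pi(b)$. Then there are real-valued real-analytic functions $c_j$ near $b$ on $Y$ such that*
$$\operatorname{Im}t=\sum_j c_j\operatorname{Im}u_j .$$

*Proof.* Let $\mathcal E$ be the ring of germs at $b$ of complex-valued real-analytic functions on $Y$. Put $\delta f=f-\bar f$, so that
$$\delta(fg)=g\,\delta f+\bar f\,\delta g. \tag{3.1}$$
Let $J\subset\mathcal E$ be the ideal generated by the $\delta u_j$. It suffices to prove $\delta t\in J$, since we can then take real parts of the coefficients.

For a real convergent power series $\phi$, we have $\delta(\phi(u))=\phi(u)-\phi(\bar u)\in J$. Hence the assertion is unchanged by real coordinate changes in $u$, and by substitutions $t\mapsto t+\phi(u)$.

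We prove the lemma for each map $Y\to X_i\subset W_i$, by downward induction on $i$. Let $a\in X_i$ be the image of $b$, and let $P$, of degree $m$, be the Weierstrass polynomial.

If $m=1$, then $t=-a_1(u)$ on $Y$, and we are done. By Lemma 1, this covers $i=s$. If $i<s$ and $a\notin Z_i$, the next blow-up is an isomorphism near $a$, and the induction hypothesis applies. So assume $m\ge2$ and $a\in Z_i$.

*The centre.* Replace $t$ by $t+a_1(u)/m$, so that $a_1=0$. By Lemma 1 and (H), $P$ has multiplicity $m$ along $Z_i$ near $a$. Therefore $\partial_t^{m-1}P=m!\,t$ vanishes on $Z_i$. After a real coordinate change in $u$,
$$Z_i=\{t=u_1=\dots=u_k=0\}.$$
The multiplicity condition gives $P\in(t,u_1,\dots,u_k)^m$, so $a_j\in(u_1,\dots,u_k)^j$. Here $k\ge1$, since otherwise $P=t^m$ would not be reduced. The usual bound for the roots of a monic polynomial now gives
$$|t|\le C\max_{j\le k}|u_j|$$
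at all complex points of $X_i$ near $a$.

*The chart.* Let $a'\in X_{i+1}$ be the image of $b$. The strict transform is the closure of $X_i\setminus Z_i$. By the last inequality, after renumbering $u_1,\dots,u_k$, the point $a'$ lies in the chart
$$t=u_1t',\qquad u_j=u_1u_j'\quad(2\le j\le k),\qquad u_j=u_j'\quad\text{for the other }j .$$
The functions $t'$ and $u_j'$ are holomorphic on $Y$ near $b$.

*Case 1: some $u_j'(b)$ is not real.* Then $2\le j\le k$. The functions
$$\beta=\operatorname{Im}t'/\operatorname{Im}u_j',\qquad \alpha=t'-\beta u_j'$$
are real-valued and real-analytic near $b$. Multiplying $t'=\alpha+\beta u_j'$ by $u_1$ gives $t=\alpha u_1+\beta u_j$. Hence $\delta t\in J$.

*Case 2: all $u'_j(b)$ are real.* The strict transform has equation $P'=u_1^{-m}P$. This is monic in $t'$, with real analytic coefficients. It is real-rooted for real $u'$ with $u_1\ne0$, and by continuity also when $u_1=0$. Thus $t'(b)$ is real, so $a'$ is a real point.

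Centre the coordinates at $a'$. This real translation does not change $\delta t'$ or $\delta u_j'$. Weierstrass preparation of $P'$ at $a'$ gives a hyperbolic Weierstrass polynomial. By induction, $\delta t'$ lies in the ideal $J'$ generated by the $\delta u_j'$.

For $2\le j\le k$, (3.1) gives
$$\bar u_1\,\delta u_j'=\delta u_j-u_j'\,\delta u_1\in J.$$
The other generators of $J'$ already lie in $J$. Hence $\bar u_1J'\subset J$, and
$$\delta t=t'\,\delta u_1+\bar u_1\,\delta t'\in J.\qquad∎$$

Blowing up real-rooted families is a technique of Kurdyka and Paunescu [KP]. The calculation with $\delta$ is modelled on the strict closure of rings studied by Lipman [Li].

## 4. From local currents to a pencil

In this section, $Y\subset\mathbb P^\nu$ is any smooth irreducible complex projective variety, with affine cone $\hat Y$, and $\pi:Y\to\mathbb P(V_{\mathbb C})$ is a morphism. Let $F,B\subset V\setminus\{0\}$ be compact sets, with images $[F],[B]$ in projective space. Assume:

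- $[F]$ is disjoint from $\pi(Y)$;
- $[B]\subset\pi(Y)$, and $\pi$ is an isomorphism over a neighbourhood of $[B]$ in $\pi(Y)$.

For $x\in B$, let $\sigma(x)\in Y$ be the unique preimage of $[x]$. Using Fubini–Study distances, put
$$\rho(w,x)=\operatorname{dist}(\pi(w),[x])^2 .$$
By compactness, $\rho$ is bounded away from zero on $Y\times F$. On $Y\times B$ it is uniformly comparable to $\operatorname{dist}(w,\sigma(x))^2$.

A *current* on an open set $U\subset Y$ is a real-analytic map $K:U\to V^*$ such that the complex-linear extension of $K(w)$ annihilates the line $\pi(w)$. It is *positive* if, for some $c>0$,
$$K(w)\cdot x\ge c\,\rho(w,x)\qquad(w\in U,\ x\in F\cup B).$$

**Proposition 3.** *Suppose that every point of $Y$ has a neighbourhood carrying a positive current. Then there is a pencil $L$ such that $\det L$ vanishes on $\pi(Y)$, $L\succ0$ on $F$, and $L\succeq0$ on $B$.*

Steps 1, 3 and 4 of the proof adapt [KN]. Step 2 replaces their use of the determinantal representation from [K1].

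*Proof.* Call a current on $Y$ *algebraic* if it equals $p(w,\bar w)/|w|^{2k}$, where $p$ is a vector of forms of bidegree $(k,k)$. We may always increase $k$.

**Step 1: Gram matrices.** Let $v_k$ be a column of forms giving a basis of the degree-$k$ part of the homogeneous coordinate ring of $Y$. Since $Y$ is irreducible, the values of $v_k$ on any nonempty open subset of $\hat Y$ span the whole column space.

We use the following polarization principle. If $\phi$ is a holomorphic column on an open subset of $\hat Y\setminus\{0\}$ and $v_k(w)^*\phi(w)=0$ there, then $\phi=0$. Indeed, a power series expansion in a chart gives $v_k(z)^*\phi(w)=0$ for independent $z,w$, and the vectors $v_k(z)$ span.

Hence each real-valued form of bidegree $(k,k)$ equals $v_k^*Hv_k$ on $\hat Y$ for a unique Hermitian matrix $H$, its *Gram matrix*. For an algebraic current we obtain
$$|w|^{2k}K(w)\cdot x=v_k(w)^*H(x)v_k(w),$$
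with $H$ linear in $x$. Extend $H$ complex-linearly. Apply polarization to $H(y(w))v_k(w)$, where $y(w)$ is a local holomorphic lift of $\pi$. This gives
$$H(y)\,v_k(w)=0\qquad\text{for all }y\in\pi(w). \tag{4.1}$$

For $x\in B$ and unit representatives $w$ and $s$, with $[s]=\sigma(x)$, it follows that
$$K(w)\cdot x=(v_k(w)-v_k(s))^*H(x)(v_k(w)-v_k(s)).$$
Therefore every algebraic current satisfies
$$|K(w)\cdot x|\le C\rho(w,x)\qquad(w\in Y,\ x\in F\cup B). \tag{4.2}$$

**Step 2: algebraic currents generate all local currents.** Fix $b\in Y$ and a regular lift $y$ of $\pi$ near $b$. Let $\bar Y$ be the conjugate variety, and let $\mathcal O$ be the algebraic local ring of $Y\times\bar Y$ at $(b,\bar b)$. Restriction to the points $(w,\bar w)$ identifies $\mathcal O^{an}$ with the ring of complex-valued real-analytic germs on $Y$ at $b$.

A current solves the linear system
$$K\cdot y=0,\qquad K\cdot\bar y=0,$$
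whose coefficients lie in $\mathcal O$. By (S), it is an $\mathcal O^{an}$-linear combination of solutions over $\mathcal O$.

Clear denominators in such a solution and homogenize. Up to a unit, it then has the form $p(w,\bar w)/|w|^{2k}$. By analytic continuation, this expression annihilates $\pi(w)$ and its conjugate for all $w\in Y$. Its real and imaginary parts are therefore algebraic currents.

Taking real parts, we conclude that near $b$ every current is a finite combination of algebraic currents with real-valued analytic coefficients.

**Step 3: gluing.** Cover $Y$ by finitely many open sets carrying positive currents with expansions as in Step 2. A partition of unity gives algebraic currents $K_j$ and continuous real functions $\phi_j$ on $Y$ such that
$$\sum_j\phi_j(w)K_j(w)\cdot x\ge c\,\rho(w,x)\qquad(w\in Y,\ x\in F\cup B).$$
The real-valued functions $p(w,\bar w)/|w|^{2k}$ form a unital algebra that separates points of $Y$. By Stone–Weierstrass, they approximate each $\phi_j$ uniformly. By (4.2), a sufficiently close approximation preserves the inequality with $c/2$ in place of $c$.

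We obtain a positive algebraic current $K$ on $Y$. Take its degree $k\geq2$ so large that $Y$ is cut out, as a scheme, by a column $f$ of forms of degree $k$. Let $H$ be its Gram matrix, and put $\Phi_x=v_k^*H(x)v_k$.

**Step 4: the curl penalty.** Fix $x_*\in B$. Renumber the coordinates so that, for $x\in B$ near $x_*$, the point $\sigma(x)$ has a representative $s_x=(1,s_1(x),\dots,s_\nu(x))$. Let $g_x(w)$ be the column with entries $w_i-s_i(x)w_0$, $1\le i\le\nu$. Expanding in $w_0$ and $g_x$ gives
$$v_k(w)=w_0^kv_k(s_x)+E_x(w)g_x(w),\qquad f(w)=R_x(w)g_x(w).$$
The entries of $E_x$ and $R_x$ are forms of degree $k-1$, with coefficients continuous in $x$. By (4.1),
$$\Phi_x=g_x^*M_xg_x,\qquad M_x=E_x^*H(x)E_x .$$

Only the values of $\zeta^*M_x\zeta$ on the "gradient modes" $\zeta=g_x(w)$, $w\in\hat Y$, matter. We penalize the other modes by
$$\zeta^*Q_x\zeta=|w|^{2k-4}\,|g_x(w)\wedge\zeta|^2+|R_x(w)\zeta|^2 .$$
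Both $M_x$ and $Q_x$ have bidegree $(k-1,k-1)$, and $g_x^*Q_xg_x=0$ on $\hat Y$.

We claim that $\zeta^*M_x\zeta>0$ whenever $w\ne0$, $\zeta\ne0$ and $\zeta^*Q_x\zeta=0$.

- Suppose $g_x(w)\ne0$. Then $\zeta$ is a nonzero multiple of $g_x(w)$, so $f(w)=0$. Thus $[w]\in Y\setminus\{\sigma(x)\}$, where $\Phi_x>0$.
- Suppose $g_x(w)=0$. Scale so that $w=s_x$. The matrix $R_x(s_x)$ is the Jacobian of $f$ in the chart $w_0=1$, so $\zeta$ is tangent to $Y$. Along an arc $w(\epsilon)=s_x+\epsilon(0,\zeta)+O(\epsilon^2)$ in this chart of $Y$, we have $\Phi_x=|\epsilon|^2\zeta^*M_x(s_x)\zeta+O(|\epsilon|^3)$. Positivity of $K$ bounds this below by $c'|\epsilon|^2$ with $c'>0$.

This proves the claim. By compactness of $\{|w|=|\zeta|=1\}$, there is $\gamma>0$ with $M_{x_*}+\gamma Q_{x_*}\succ0$ for all $w\ne0$. By (Q), for some $N$ the form
$$|w|^{2N}\zeta^*(M_x+\gamma Q_x)\zeta$$
has a positive definite coefficient matrix at $x=x_*$. By continuity, the same holds for nearby $x\in B$. Now substitute $\zeta=g_x(w)$. On $\hat Y$ the penalty vanishes, so $|w|^{2N}\Phi_x$ is a sum of squared moduli of forms there. Its Gram matrix is thus positive semidefinite.

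Next fix $x_*\in F$. For large $\gamma$, the form $\Phi_{x_*}+\gamma|f|^2$ is positive for all $w\ne0$. The scalar case of (Q) shows that, for some $N$, the Gram matrix of $|w|^{2N}\Phi_x$ is positive definite for all $x$ near $x_*$.

Both conclusions persist when $N$ increases. By compactness, one $N$ works on all of $F\cup B$. Let $\tilde H(x)$ be the Gram matrix of $|w|^{2N}\Phi_x$. It is linear in $x$, positive definite on $F$, and positive semidefinite on $B$. Since $v_{k+N}$ has no zero on $Y$, (4.1) in degree $k+N$ shows that $\det\tilde H$ vanishes on $\pi(Y)$. The real pencil
$$L(x)=\begin{pmatrix}\operatorname{Re}\tilde H(x)&-\operatorname{Im}\tilde H(x)\\ \operatorname{Im}\tilde H(x)&\operatorname{Re}\tilde H(x)\end{pmatrix}$$
has the same positivity properties, and $\det L=(\det\tilde H)^2$. ∎

## 5. Proofs of Theorems A, B and C

Let $G$ be the union of $\Lambda^\circ$ and the set of regular boundary points. The geometric facts in the next lemma, and the curvature statement used later, are close to those in [NS] and [KN]. We include proofs.

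**Lemma 4.** *Let $d\ge2$.*

*(a) If $x\in\partial\Lambda$ and $\nabla h(x)\ne0$, then $\partial_eh(x)\neq0$ and $-x\notin\Lambda$. Near $x$, the real zero set of $h$ equals $\partial\Lambda$.*

*(b) If $x\in G$ and $y\in V\setminus\mathbb Rx$, then $t\mapsto h(y+tx)$ is a nonzero polynomial with only real roots.*

*(c) If $x\in G$ and $y\in\Lambda\setminus\mathbb Rx$, then the open segment between $x$ and $y$ lies in $\Lambda^\circ$.*

*(d) The set $G$ is convex and relatively open in $\Lambda$, and $0\notin G$.*

*Proof.* (a) Apply Weierstrass preparation at $x$ in the direction $e$. By Lemma 1, $0$ is a simple root of $h(x+te)$. It is the largest root, and $\partial\Lambda$ is the set where the largest root is $0$. The implicit function theorem gives the local statement. If $-x\in\Lambda$, all $d\geq2$ roots would be $0$, a contradiction.

(b) For $x\in\Lambda^\circ$, use (G). For regular $x$, the polynomial is nonzero by definition. It is the limit of the real-rooted polynomials $h(y+t(x+\epsilon e))$ as $\epsilon\downarrow0$, so Hurwitz's theorem applies.

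(c) Otherwise convexity puts the whole segment in $\partial\Lambda$. Then $h$ vanishes on the span of $x$ and $y$, contradicting (b).

(d) Clearly $0\notin G$. For $x\in G$ we have $-x\notin\Lambda$: use (a) on the boundary, and the signs of the roots in the interior. Together with (c), this gives convexity. The union of the planes on which $h$ vanishes is closed, by compactness of the Grassmannian. This gives relative openness. ∎

### Proof of Theorem C

**Reductions.** Normalize each complex irreducible factor of $h$ to equal $1$ at $e$. On every real line $x+te$ it is monic and real-rooted, so it is real and hyperbolic. Each point of $D$ is interior or regular for each factor. Taking direct sums of pencils, with multiplicities, we may assume that $h$ is irreducible over $\mathbb C$. For $d=1$, take $L=h/h(e)$. So let $d\ge2$.

Let $B$ be a compact neighbourhood of $D\cap\partial\Lambda$ in $\partial\Lambda$ consisting of regular points. It may be empty if $D\subset\Lambda^\circ$. Write each $x\in D$ as $x'+\mu(x)e$, with $x'\in\partial\Lambda$ and $\mu\ge0$ continuous. For small $\epsilon>0$, the inequality $\mu(x)\le\epsilon$ implies $x'\in B$. Put
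$$F=\{e\}\cup\{x\in D:\mu(x)\ge\epsilon\}\subset\Lambda^\circ.$$
Then $D$ lies in the convex cone generated by $F\cup B$. By Lemma 4(d), $S=\operatorname{conv}(F\cup B)$ is a compact subset of $G$.

Apply (H) to the projective hypersurface $X=\{h=0\}$. The map $\pi:Y\to X$ and the sets $F,B$ satisfy the assumptions of Section 4. We construct a positive current near each $b\in Y$.

**Case I: $\pi(b)\notin[S]$.** The values at $b$ of germs of currents form a linear subspace $\Sigma\subset V^*$. We show that its annihilator $\Sigma^\perp$ contains no point $x\in S$.

Suppose first that $\pi(b)=[y]$ is not real. The real covectors annihilating $\pi(w)$ form a real-analytic vector bundle near $b$. Hence $\Sigma^\perp=\operatorname{span}(\operatorname{Re}y,\operatorname{Im}y)$. If this plane contained $x$, then $y$ would be proportional to $y'+tx$, with $y'\in V\setminus\mathbb Rx$ and $t\notin\mathbb R$. This contradicts Lemma 4(b).

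Suppose next that $\pi(b)=[y]$ with $y$ real. Complete $y,x$ to a basis $y,x,e_1,\dots,e_l$ of $V$, and use the affine chart
$$(t,u)\mapsto\Big[y+tx+\sum_j u_je_j\Big].$$
By Lemma 4(b) and Weierstrass preparation, $X$ is defined near $[y]$ by a hyperbolic Weierstrass polynomial. Lemma 2 gives real-valued functions $c_j$ such that $c_0=t-\sum_{j\ge1} c_ju_j$ is also real-valued. The formulas
$$K\cdot x=1,\qquad K\cdot y=-c_0,\qquad K\cdot e_j=-c_j$$
define a current near $b$. Hence $x\notin\Sigma^\perp$.

Now separate the compact convex set $S$ from the subspace $\Sigma^\perp$. This gives a current $K$ with $K(b)>0$ on $S$. Since $\rho$ is bounded, $K$ is positive near $b$.

**Case II: $\pi(b)=[x_*]$ with $x_*\in S$.** Then $x_*$ is a regular boundary point, and $\pi$ is an isomorphism near $b$. Choose linear coordinates $(z,p,q)\in\mathbb R\times\mathbb R^l\times\mathbb R$ such that $x_*=(1,0,0)$, $e=(0,0,1)$, and the tangent hyperplane at $x_*$ is $q=0$.

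In the chart $z=1$, the hypersurface is locally $q=\phi(p)$, and $\Lambda$ is locally $q\ge\phi(p)$. Here $\phi$ is a real convergent power series, convex on real points, with $\phi(0)=0$ and $\nabla\phi(0)=0$.

*The Hessian $\nabla^2\phi(0)$ is positive definite.* Otherwise $\phi(sv)$ vanishes to order at least $3$ in $s$ for some real $v\ne0$. It is not identically zero, since $x_*$ is regular. So $\phi(sv)/s$ vanishes to a finite order that is at least $2$. For small real $\epsilon$ of a suitable sign, the equation $\phi(sv)/s=\epsilon$ then has a small nonreal solution $s$. This gives $h\big((0,v,\epsilon)+s^{-1}x_*\big)=0$, contradicting Lemma 4(b).

Use $p=\alpha+i\beta$ as a complex coordinate on $Y$ near $b$, and put
$$\theta(p)=\frac12\int_{-1}^1\nabla\phi(\alpha+is\beta)\,ds .$$
This vector is real, and $\theta\cdot\beta=\operatorname{Im}\phi(p)$. Define a real covector $K(p)$ by
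$$K(p)\cdot(1,p',q')=q'-\operatorname{Re}\phi(p)-\theta(p)\cdot(p'-\alpha).$$
It annihilates $(1,p,\phi(p))$, so $K$ is a current. Taylor expansion gives
$$\theta=\nabla\phi(\alpha)+O(|\beta|^2),\qquad \operatorname{Re}\phi(p)=\phi(\alpha)-\tfrac12\beta^T\nabla^2\phi(\alpha)\beta+O(|\beta|^4).$$
For small real $p'$ and small complex $p$, it follows that
$$\begin{aligned}K(p)\cdot(1,p',\phi(p'))={}&\phi(p')-\phi(\alpha)-\nabla\phi(\alpha)\cdot(p'-\alpha)+\tfrac12\beta^T\nabla^2\phi(\alpha)\beta\\&+O\big(|\beta|^2|p'-\alpha|+|\beta|^4\big)\\ \ge{}& c\,|p'-p|^2 .\end{aligned}$$

If $x\in F\cup B$ and $[x]$ lies in a small open neighbourhood of $[x_*]$, then $x\in B$. Since $-x_*\notin\Lambda$, the point $x$ is a positive multiple of some $(1,p',\phi(p'))$, with factor bounded away from zero. So the required inequality holds for these $x$.

The remaining $x\in F\cup B$ form a compact set. On it, $K(0)\cdot x=q(x)>0$, by Lemma 4(c) and the fact that $q=0$ supports $\Lambda$. This strict inequality persists for small $p$. Thus $K$ is positive near $b$.

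**Conclusion.** Proposition 3 gives a pencil with $L(e)\succ0$, $L\succeq0$ on $D$, and $\det L=0$ on $X$. Since $h$ is irreducible, it divides $\det L$. If $L(x)\succeq0$, then $L(x+te)\succ0$ for all $t>0$. Hence $h(x+te)\ne0$ for all $t>0$, and $x\in\Lambda$. ∎

### Proof of Theorem A

The case $d=1$ is trivial, so let $d\geq2$. We show that every $x\in\partial\Lambda\setminus\{0\}$ is regular.

Suppose $h$ vanishes on a plane $E$ containing $x$. The set $\partial\Lambda\cap(E\setminus\{0\})$ is nonempty and closed in $E\setminus\{0\}$. By Lemma 4(a) it is also open. Since $E\setminus\{0\}$ is connected, $-x\in\Lambda$. This contradicts Lemma 4(a).

Now apply Theorem C to the intersection $D$ of $\Lambda$ with a unit sphere. It gives $\Lambda=\{L\succeq0\}$. ∎

### Proof of Theorem B

Apply Theorem C to
$$D=\{(\lambda(\xi)+\varepsilon,\xi):|\xi|=1\}\subset\Lambda^\circ.$$
After a congruence, $L=\tau I-A(\xi)$. Positivity on $D$ gives the upper bound on $\lambda_{\max}(A(\xi))$. Divisibility gives the lower bound. ∎

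## 6. Proof of Theorem D

The monic irreducible factors of $P$ over $\mathbb C$ are real-rooted at real $x$, so they have real coefficients. Give $t$ weight $k$ and each $x_i$ weight $1$. Weighted degree is additive, so the factors satisfy the same degree bounds as $P$. Taking direct sums, we may assume that $P$ is irreducible over $\mathbb C$.

Homogenize each $a_j$ to degree $jk$ with a new variable $x_0$. The resulting polynomial $\tilde P$ is irreducible. It is real-rooted for real $(x_0,\dots,x_n)$ with $x_0\neq0$, and by continuity also for $x_0=0$.

It defines a hypersurface $X$ in the total space $W$ of the line bundle $\mathcal O_{\mathbb P^n}(k)$. This hypersurface is finite over $\mathbb P^n$, hence projective. Let $Y\to X$ be the resolution from (H). Compose it with the morphism
$$W\to\mathbb P(V_{\mathbb C}),\qquad (t,x)\mapsto[\,t:(x^\alpha)_{|\alpha|=k}\,],$$
where $V$ has one coordinate for $t$ and one for each monomial of degree $k$ in $x_0,\dots,x_n$. The image avoids $[e]$, where $e=(1,0,\dots,0)$. We apply Proposition 3 with $F=\{e\}$ and $B=\varnothing$.

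Near $b\in Y$, work in a chart $x_i=1$, and call the other base coordinates $u_j$. In this chart, the functions $1$ and $u_j$ are among the monomials $x^\alpha$. So any identity
$$t=c_0+\sum_jc_ju_j$$
with real-valued real-analytic coefficients gives a current with $K\cdot e=1$. Such a current is positive.

If some $u_j(b)$ is not real, take $c_j=\operatorname{Im}t/\operatorname{Im}u_j$, $c_0=t-c_ju_j$, and the other coefficients zero. If all $u_j(b)$ are real, then $t(b)$ is real, and Lemma 2 supplies the identity.

Proposition 3 now gives a pencil that, after a congruence, has the form $tI-\sum_\alpha x^\alpha A_\alpha$. Its determinant vanishes on $X$ and is therefore divisible by $\tilde P$. Setting $x_0=1$ completes the proof. ∎

**Scope.** The proofs give no bound on the size of the matrices. They also do not decide whether all cones in Scheiderer's larger Nash-smooth class are spectrahedral.
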